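\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{Homotopy types and eigenvalue pinching\\ in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a surgery theorem for positive Ricci curvature along arbitrary polyhedra of codimension at least three. For $n\geq7$ it gives closed $n$-manifolds with $\Ric>0$ which have any prescribed simply connected homotopy type below the middle dimension, or any prescribed simply connected rational homotopy type of dimension at most $n-4$ as a retract. In particular, for every closed simply connected manifold $X$, the product $X\times\S^4$ has the rational homotopy type of a closed manifold with $\Ric>0$. These examples can be taken with $\Ric\geq n-1$ and with $n-1$ eigenvalues arbitrarily close to $n$. Conversely, we show that this pinching forces simple connectivity.
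\end{abstract}

\section{Introduction}

{\bf Unless otherwise stated, manifolds are smooth, and $M$ is closed, connected and of dimension $n$.} Given a metric on $M$, we write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$ for the eigenvalues of its Laplacian. If $\Ric\geq n-1$, then $\pi_1(M)$ is finite by the theorem of S.~Myers, and $\lambda_1\geq n$ by that of A.~Lichnerowicz. Building on work of T.~Colding \cite{Co}, J.~Cheeger and T.~Colding \cite{CC1} and P.~Petersen \cite{Pe}, E.~Aubry proved the following sphere theorem.

\begin{theo}[E.~Aubry, \cite{Au}]\label{Aubry}
There is $\epsilon(n)>0$ such that, if $\Ric\geq n-1$ and $\lambda_n\leq n+\epsilon(n)$, then $M$ is diffeomorphic to $\S^n$.
\end{theo}

One pinched eigenvalue is not enough, by examples of M.~Anderson \cite{An1} and Y.~Otsu \cite{Ot}, and \cite{Au} asks what happens in between. Behind this lies a more basic question: how complicated can a simply connected $n$-manifold with $\Ric>0$ be?

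For scalar curvature, the surgery theorem of M.~Gromov and H.~B.~Lawson \cite{GL} and of R.~Schoen and S.-T.~Yau \cite{ScY} produces every homotopy type below the middle dimension. For Ricci curvature no further obstruction is known in the simply connected case, but the constructions are much more rigid. The surgery theorems of J.-P.~Sha and D.~Yang \cite{SY}, D.~Wraith \cite{Wr} and P.~Reiser \cite{Re} need a sphere whose neighbourhood has a prescribed metric and is large compared with the sphere. Together with the gluing method of G.~Perelman \cite{Per,Bu}, they give many connected sums, sphere bundles and boundaries of plumbings, among them many highly connected manifolds \cite{CW}. They do not allow one to prescribe a homotopy type.

The aim of this article is to prove a surgery theorem without such a metric hypothesis, and to draw its consequences for both questions. We say that $M$ has {\sl property $(P)$} if, for every $\epsilon>0$, it carries a metric with
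$$\Ric\geq n-1\qquad\mbox{and}\qquad\lambda_{n-1}\leq n+\epsilon.$$
Corners of products are always understood to be rounded. Our first result is:

\begin{main}\label{A}
Let $n\geq7$, and let $U\subset\R^{n-1}$ be a compact simply connected domain whose boundary components are smooth and simply connected. Then $M=\partial(U\times D^2)$ has property $(P)$. In particular it carries a metric of positive Ricci curvature.
\end{main}

The domain $U$ is a retract of $M$, and it can be a regular neighbourhood of any simply connected polyhedron of codimension at least three. This gives:

\begin{corollary}\label{half}
Let $n\geq7$, and let $Y$ be a simply connected CW complex with finite skeleta. There is a closed $n$-manifold $M$ with property $(P)$ and a map $M\to Y$ which is bijective on $\pi_j$ for $j<\lfloor n/2\rfloor$ and surjective for $j=\lfloor n/2\rfloor$.
\end{corollary}

So in a fixed dimension, and in the simply connected case, positive Ricci curvature places no restriction below the middle dimension on homotopy groups, torsion, cup products or cohomology operations. Taking for $U$ a collar of a hypersurface, we also get:

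\begin{corollary}
If $X\subset\R^{m+1}$ is a closed simply connected hypersurface and $m\geq5$, then $X\times\S^2$ has property $(P)$.
\end{corollary}

\begin{remark}
The proof also shows that $\S^{n-2}\times\S^2$ has property $(P)$ for all $n\geq4$. In these dimensions Theorem \ref{Aubry} therefore needs all $n$ eigenvalues.
\end{remark}

Over the rationals we can go far beyond the middle dimension:

\begin{main}\label{B}
Let $n\geq7$, and let $K$ be a finite simply connected CW complex of dimension at most $n-4$. There is a closed simply connected $n$-manifold $M$ with property $(P)$ which retracts onto a subspace having the rational homotopy type of $K$. If $K$ is a closed manifold of dimension $n-q$, then $M$ has the rational homotopy type of $K\times\S^q$.
\end{main}

In particular, {\sl for every closed simply connected manifold $X$, the product $X\times\S^4$ has the rational homotopy type of a closed manifold with $\Ric>0$} (the case $\dim X\leq2$ being trivial).

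The surgery theorem behind these results holds in any ambient manifold of positive Ricci curvature. We write $D(\xi)$ for the disc bundle of a vector bundle $\xi$.

\begin{main}\label{C}
Let $B$ be a compact connected Riemannian manifold with $\Ric>0$. Suppose that $B$ is obtained from a compact manifold $U$ by attaching handles of index at least $3$, and let $\xi$ be a real vector bundle of rank at least $2$ over $U$.

\noindent$(i)$ If $\partial B$ is non-empty and convex, then $\partial D(\xi)$ carries a metric with $\Ric>0$.

\noindent$(ii)$ If $B$ is closed, then $\partial D(\xi\oplus\R)$ carries a metric with $\Ric>0$.
\end{main}

For example, let $B$ be closed and let $N$ be a smooth regular neighbourhood of any subpolyhedron of codimension at least three. Then, for every $m\geq2$, one may replace $N\times\S^m$ by $\partial N\times D^{m+1}$ in $B\times\S^m$ and keep $\Ric>0$. The connected sums of \cite{SY} correspond to a finite set of points in a sphere. Theorem \ref{C} also gives an integral counterpart of Theorem \ref{B}:

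\begin{corollary}\label{product}
If $X$ is a closed simply connected manifold of dimension $m\geq3$, then $X\times\S^q$ carries a metric with $\Ric>0$ for every $q\geq2m-1$.
\end{corollary}

Finally, one topological property of the sphere does survive the loss of an eigenvalue in Theorem \ref{Aubry}:

\begin{main}\label{D}
For $n\geq2$ there is $\epsilon(n)>0$ such that, if $\Ric\geq n-1$ and $\lambda_{n-1}\leq n+\epsilon(n)$, then $M$ is simply connected.
\end{main}

\begin{remark}
All the manifolds constructed here are boundaries, and our metrics have small volume. We do not decide whether every closed simply connected manifold of positive scalar curvature admits $\Ric>0$.
\end{remark}

\noindent{\sc Plan of the article:}
In Section 2 we consider manifolds with convex boundary and a positive function $u$, which will be the relative size of a small fibre. The relevant curvature is a Bakry--\'Emery tensor, whose relation to collapsing fibres is described by J.~Lott \cite{Lo}; see \cite{RT,Li} for surgery results on this tensor. In Section 3 we drill a disc of codimension at least three out of such a manifold. Over a {\sl point} of the base, the idea of using a small fibre to change the topology is well known. It appears in \cite{SY}, in Anderson's gluing of Schwarzschild metrics \cite{An2,An3}, and more recently in \cite{HNW,Zh}. What is new here is that the disc is arbitrary and may end on earlier holes, and that we stop at a convex boundary before the fibre closes. The size of the fibre thus remains free, and the operation can be repeated at will. The fibres are closed once, at the end, in Section 4. Section 5 proves Theorems \ref{A} and \ref{C}, and Section 6 proves Theorem \ref{B}. Section 7 discusses optimality and proves Theorem \ref{D}.

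\section{Weighted manifolds with convex boundary}

\noindent{\bf Admissible pairs:}
\smallskip

In Sections 2 to 4 we fix a number $\rho\geq0$, and $U$ is a compact manifold of dimension $n-1$. Second fundamental forms are taken with respect to the outward normal $\nu$, with the sign which makes Euclidean balls convex. To a metric $g$ and a smooth function $u>0$ on $U$ we associate the metric $\bar g=g+u^2d\theta^2$ on $U\times\S^1$. Its Ricci tensor is
\begin{equation}\label{warp}
\Ric_{\bar g}=\Bigl(\Ric_g-\frac{\nabla^2u}{u}\Bigr)-\frac{\tr\nabla^2u}{u}\,u^2d\theta^2.
\end{equation}
{\sl The pair $(g,u)$ is called admissible if $\Ric_{\bar g}>\rho\,\bar g$ and $\partial U$ is strictly convex for $g$.} Nothing is required of $\partial_\nu u$. Admissibility is unchanged when $u$ is multiplied by a positive constant.

For a metric $G$ in dimension $N$ and a function $\psi$, put
$$L_G\psi=(N-2)\nabla^2\psi+(\tr\nabla^2\psi)\,G.$$
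The formula for conformal changes \cite[1.159]{Be} gives
\begin{equation}\label{conf}
\Ric_{e^{-2\psi}G}\geq\Ric_G+L_G\psi-(N-2)|d\psi|_G^2\,G.
\end{equation}

We fix a smooth function $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We also need a smoothing of $\max(t,0)$. Let $b(s)=\bigl(1+e^{-s/(1-s^2)}\bigr)^{-1}$ on $(-1,1)$, extended by $0$ on the left and by $1$ on the right, and let $\beta_\eta(t)=\int_{-\infty}^tb(s/\eta)\,ds$. Then $\beta_\eta(t)=\max(t,0)$ for $|t|\geq\eta$, and
\begin{equation}\label{beta}
0\leq\beta_\eta'\leq1,\qquad\beta_\eta''\geq\eta^{-1}\beta_\eta'(1-\beta_\eta').
\end{equation}

\noindent{\bf Gluing:}
\smallskip

The next lemma is due to G.~Perelman \cite{Per} when $\rho=0$. We include a proof of the form that we use.

\begin{lemma}\label{glue}
Let two compact manifolds with $\Ric>\rho$ be glued by an isometry between unions of boundary components, along which the sum of the second fundamental forms is positive definite. Then the metric can be smoothed in an arbitrarily small neighbourhood of the seam, keeping $\Ric>\rho$. If both metrics have the form $g+u^2d\theta^2$ and the gluing respects this form, so does the result.
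\end{lemma}

\begin{proof}
In normal coordinates the metric is $dt^2+G_t^-$ for $t\leq0$ and $dt^2+G_t^+$ for $t\geq0$. Extend both families smoothly across $t=0$ and write $G_t^+-G_t^-=tk_t$. By hypothesis $k_0$ is negative definite. Put $G_t=G_t^-+\beta_\eta(t)k_t$.

Let $|t|\leq\eta$, and let $J^\pm$ be the $2$-jets of the two metrics at $(x,0)$. The $2$-jet of $dt^2+G_t$ at $(x,t)$ is $(1-\beta_\eta')J^-+\beta_\eta'J^++O(\eta)$, except for an additional term $\beta_\eta''k_t$ in $\partial_t^2G_t$. The Ricci tensor is the sum of a term linear in the second derivatives of the metric and a term quadratic in the first derivatives. Hence
$$\Ric=(1-\beta_\eta')\Ric^-+\beta_\eta'\Ric^+-\tfrac12\beta_\eta''\bigl(k_t+(\tr k_t)\,dt^2\bigr)+O\bigl(\beta_\eta'(1-\beta_\eta')\bigr)+O(\eta).$$
By (\ref{beta}), the third term dominates the fourth when $\eta$ is small. The last assertion is clear from the formula for $G_t$.
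\end{proof}

\noindent{\bf Modifications of the boundary:}

\begin{lemma}\label{corner}
Suppose that $\Ric_{\bar g}>\rho\,\bar g$, and that $\partial U$ is convex, or consists of two convex faces meeting orthogonally along a corner. Then we obtain an admissible pair by changing $g$ and rounding the corner in an arbitrarily small neighbourhood of $\partial U$.
\end{lemma}

\begin{proof}
Extend $g$ and the faces slightly, and let $d_i$ be the signed distance to the $i$-th face, positive inside. The function $w=-\sum_i\bigl(1-\chi(d_i/\eta)\bigr)d_i$ satisfies $\partial_\nu w=1+O(\eta)$ on each face, because $\langle\nabla d_1,\nabla d_2\rangle$ vanishes on the corner. Fix a small $\eta$ and replace $g$ by $e^{2sw}g$, with $s>0$ small. The Ricci inequality persists and the faces become strictly convex.

Now let $d_i$ refer to the new metric. For $\kappa$ large, the functions $h_i=e^{-\kappa d_i}-1$ have positive definite Hessians near the corner. There $h=h_1+\beta_{\eta'}(h_2-h_1)$ has non-zero gradient, and its Hessian is at least a convex combination of $\nabla^2h_1$ and $\nabla^2h_2$. For $\eta'$ small, $\{h\leq0\}$ is the required rounding of $\{\max(h_1,h_2)\leq0\}$.
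\end{proof}

\begin{lemma}\label{double}
An admissible pair can be modified in an arbitrarily small neighbourhood of $\partial U$, keeping $\Ric_{\bar g}>\rho\,\bar g$, so that $g=dt^2+\phi(t)^2g_\partial$ near $\partial U=\{t=0\}$. Here $g_\partial$ is a metric on $\partial U$ and $\phi$ is a smooth, positive, even function.
\end{lemma}

\begin{proof}
Let $g_\partial$ and $u_\partial$ be the restrictions of $g$ and $u$ to $\partial U$, and fix $\kappa>2+\max|\partial_\nu\log u|$. On $\partial U\times[0,\eta]$ consider the pair
$$g'=dt^2+e^{\Lambda(\eta^2-t^2)}g_\partial,\qquad u'=e^{\kappa(t-\eta)+\Lambda(\eta^2-t^2)}u_\partial,$$
where $\Lambda\geq1$ and $\Lambda\eta\leq1$. Write $\bar g'=dt^2+G_t$. We have $\partial_t^2G_t\leq(C-2\Lambda)G_t$, and all other derivatives of order at most two are bounded independently of $\Lambda$ and $\eta$. So $\Ric_{\bar g'}>\rho\,\bar g'$ once $\Lambda$ is large.

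At $t=\eta$ the second fundamental form is $-\Lambda\eta$ on $T\partial U$ and $\kappa-2\Lambda\eta$ on the circle. For $\eta$ small, Lemma \ref{glue} lets us attach this end of the collar to $U\times\S^1$. Finally, identify the enlarged manifold with $U$ by a diffeomorphism which is the identity away from the boundary.
\end{proof}

After this modification $g$ extends smoothly, by reflection, to the double of $U$. No such claim is made for $u$.

\section{Drilling in codimension at least three}

A disc $Z\subset U$ is {\sl neat} if it meets $\partial U$ transversally and $Z\cap\partial U=\partial Z$. An interior point is allowed. The {\sl exterior} of $Z$ is the complement of an open tubular neighbourhood. This section proves:

\begin{proposition}\label{drill}
Let $(g,u)$ be admissible on $U$, let $Z$ be a neat disc of codimension $c\geq3$, and let $O$ be an open neighbourhood of $Z\cup\partial U$. Then there is a compact domain $U'\subset U$, diffeomorphic to the exterior of $Z$ and containing $U\setminus O$ in its interior, with an admissible pair equal to $(g,u)$ on $U\setminus O$.
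\end{proposition}

\noindent{\bf The transverse model:}
\smallskip

In the Riemannian Schwarzschild metric, the spheres become totally geodesic exactly where the circle collapses. We need a variant in which this happens while the circle still has positive length. An arbitrarily small angle defect at infinity makes this possible.

\begin{lemma}\label{model}
Let $c\geq3$ and $\tau>0$. There are $r_0\in(0,\tau/2)$ and smooth positive functions $F,V$ on $[r_0,\infty)$, with $(F,V)$ as $C^2$-close to $(r,1)$ on $[\tau/2,\tau]$ as we wish, such that:

\noindent$(i)$ $dr^2+F^2g_{\S^{c-1}}+V^2d\theta^2$ has non-negative Ricci curvature;

\noindent$(ii)$ $F'(r_0)=0$, $F'\geq0$ and $V'>0$;

\noindent$(iii)$ $(c-1)F'/F+V'/V\geq1/r$.
\end{lemma}

\begin{proof}
Put $p=c-2\geq1$ and let $0<\delta<\frac12$. Define $f$ on $[0,\infty)$ by
$$f^{p+1}f''=\tfrac p2\bigl(1-2\delta+2\delta f^{-p}\bigr),\qquad f(0)=1,\quad f'(0)=0.$$
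Then $f'^2=1-\delta-(1-2\delta)f^{-p}-\delta f^{-2p}$, and $f'$ increases from $0$ to $\sqrt{1-\delta}$. It follows that
\begin{equation}\label{f}
(f^{p+1}f'')'<0\ \mbox{ for }s>0,\qquad p(1-f'^2)-2ff''=p\delta(1-f^{-2p})\geq0.
\end{equation}
The positive function $q=(p+1)f''/f$ is $O(s^{-p-2})$. Since $p\geq1$, the integral $\int_0^\infty sq(s)\,ds$ converges, so the Volterra equation
$$v(s)=1-\int_s^\infty(\sigma-s)q(\sigma)v(\sigma)\,d\sigma$$
has a bounded solution on $[0,\infty)$. It satisfies $v''=-qv$, $v\to1$ and $v'=\int_s^\infty qv=O(s^{-p-1})$.

We claim that $v>0$ on $[0,\infty)$. The function $W=f''v-f'v'$ tends to $0$ at infinity, and
$$W'=v\,f^{-p-1}(f^{p+1}f'')'.$$
If $v$ had a last zero $s_1\geq0$, then (\ref{f}) would give $W'<0$ on $(s_1,\infty)$, hence $W(s_1)>0$. But $W(s_1)=-f'(s_1)v'(s_1)\leq0$. This proves the claim, and it follows that $v'>0$ and $W>0$ everywhere.

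The Ricci tensor of $ds^2+f^2g_{\S^{p+1}}+v^2d\theta^2$ has the following eigenvalues, in the radial, circle and sphere directions respectively:
\begin{align*}
-(p+1)\frac{f''}f-\frac{v''}v&=0,\\
-\frac{v''}v-(p+1)\frac{f'v'}{fv}&=(p+1)\frac W{fv}>0,\\
-\frac{f''}f+p\,\frac{1-f'^2}{f^2}-\frac{f'v'}{fv}&=\frac{p(1-f'^2)-2ff''}{f^2}+\frac W{fv}>0.
\end{align*}
The function $h=(p+1)f'/f+v'/v$ is positive on $[0,\infty)$, and $sh(s)\to p+1\geq2$. So there is $s_0>0$ with $(s+s_0)h(s)\geq1$ for all $s\geq0$. For $\mu>0$ set
$$r_0=\mu s_0,\qquad F(r)=\mu f(r/\mu-s_0),\qquad V(r)=v(r/\mu-s_0).$$
Properties $(i)$ to $(iii)$ hold. As $\mu\to0$, the pair $(F,V)$ tends to $(\sqrt{1-\delta}\,r,1)$ in $C^2([\tau/2,\tau])$. It remains to choose first $\delta$ and then $\mu$ small.
\end{proof}

\noindent{\bf A conformal source of curvature:}
\smallskip

Fix $a=1-\frac1{2(n-1)}$. Since $n-1\geq c\geq3$, we have $\frac56\leq a<1$. Consider an $n$-dimensional metric $G=dr^2+G_r$ such that
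\begin{equation}\label{hyp}
\nabla^2r\geq0\qquad\mbox{and}\qquad H:=\tr\nabla^2r\geq1/r.
\end{equation}
From $\nabla^2r^a=ar^{a-1}\nabla^2r-a(1-a)r^{a-2}dr^2$ we get
\begin{equation}\label{L}
L_G(r^a)\geq ar^{a-1}\Bigl(H-\frac{(n-1)(1-a)}r\Bigr)G\geq\frac13r^{a-1}H\,G.
\end{equation}
If $0<\epsilon\leq1$ and $nr^a\leq\frac1{12}$, then $(n-2)|d(\epsilon r^a)|^2\leq\frac\epsilon{12}r^{a-1}H$. So (\ref{conf}) yields
\begin{equation}\label{gain}
\Ric_{e^{-2\epsilon r^a}G}\geq\Ric_G+\frac\epsilon4r^{a-1}H\,G.
\end{equation}
Because $a<1$, this gain absorbs any error of order $H$ near $r=0$, however small $\epsilon$ is.

\medskip
\noindent{\bf Coordinates around $Z$:}
\smallskip

We now prove Proposition \ref{drill}. All modifications take place in $O$. Apply Lemma \ref{double}, and move $Z$ by an isotopy near $\partial Z$ so that it equals $\partial Z\times[0,t_0]$ in a collar. The double of $Z$ is then a smooth submanifold of the double of $U$.

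As $Z$ is a disc, it has an orthonormal normal frame. We choose one which, in the collar, is $\phi(t)^{-1}$ times a frame independent of $t$. The frame then extends smoothly by reflection. The normal exponential map gives coordinates $(z,x)\in Z\times\R^c$ near $Z$, compatible with the reflection. Put $r=|x|$ and
$$\bar g_0=|dx|^2+g_Z+u_0^2d\theta^2,$$
where $g_Z$ and $u_0$ are the restrictions of $g$ and $u$ to $Z$. The smooth tensor $\bar g-\bar g_0$ vanishes on $\{r=0\}$. Below, $C$ denotes constants which depend only on these data.

\medskip
\noindent{\bf Reduction to a product:}
\smallskip

For small $\tau>0$ let $\bar g_\tau=\bar g_0+\chi(r/\tau)(\bar g-\bar g_0)$. In the coordinates $(z,x,\theta)$ we have, uniformly in $\tau$,
$$|\bar g_\tau-\bar g_0|\leq Cr,\qquad|\partial\bar g_\tau|\leq C,\qquad|\partial^2\bar g_\tau|\leq C/r.$$
Hence $\Ric_{\bar g_\tau}\geq-(C/r)\bar g_\tau$ and $|L_{\bar g_\tau}(r^a)-L_{\bar g_0}(r^a)|\leq Cr^{a-1}$. The metric $\bar g_0$ satisfies (\ref{hyp}) with $H=(c-1)/r\geq2/r$. By (\ref{conf}) and (\ref{L}), there is $r_1>0$, independent of $\tau$ and of $\epsilon\in(0,1]$, such that
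\begin{equation}\label{gain2}
\Ric_{e^{-2\epsilon r^a}\bar g_\tau}\geq\Ric_{\bar g_\tau}+\frac\epsilon4r^{a-2}\bar g_\tau\qquad\mbox{for }0<r\leq r_1.
\end{equation}
We take $r_1$ so small that $nr_1^a\leq\frac1{12}$ and that the tube $\{r\leq2r_1\}$ lies in $O$.

Put $\psi=\epsilon\bigl(1-\chi(r/r_1)\bigr)r^a\geq0$. Fix $\epsilon>0$ so small that $e^{-2\psi}\bar g$ has $\Ric>\rho$ outside $\{r<r_1\}$. Then fix $\tau<r_1/2$ so small that
\begin{equation}\label{tau}
\frac\epsilon4(2\tau)^{a-1}>C+\rho,
\end{equation}
where $C$ is also at least the constant in (\ref{error}) below.

The metric $e^{-2\psi}\bar g_\tau$ now has $\Ric>\rho$ everywhere off $Z\times\S^1$. For $2\tau\leq r\leq r_1$ this follows from (\ref{gain2}) and $\bar g_\tau=\bar g$. For $0<r\leq2\tau$ it follows from (\ref{gain2}) and (\ref{tau}). In both cases we use $\rho\,\bar g_\tau\geq\rho\,e^{-2\psi}\bar g_\tau$.

\medskip
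\noindent{\bf Insertion of the model:}
\smallskip

On $\{r\leq\tau\}$ our metric is $e^{-2\epsilon r^a}G_{r,1}$, where
$$G_{F,V}=dr^2+F(r)^2g_{\S^{c-1}}+g_Z+V(r)^2u_0^2\,d\theta^2.$$
Take $(F,V)$ from Lemma \ref{model}. Use the metric $e^{-2\epsilon r^a}G_{F,V}$ on $\{r_0\leq r\leq\tau/2\}$, and interpolate between $(F,V)$ and $(r,1)$ on $[\tau/2,\tau]$ with the cutoff $\chi(2r/\tau)$. If the two pairs are close enough, then $\Ric>\rho$ persists on this compact transition region.

It remains to consider $r_0\leq r\leq\tau/2$. On the product $(dr^2+F^2g_{\S^{c-1}})+g_Z$ we have
$$\frac{\nabla^2(Vu_0)}{Vu_0}=\frac{\nabla^2V}V+\frac{\nabla^2u_0}{u_0}+\frac{V'}V\bigl(dr\otimes d\log u_0+d\log u_0\otimes dr\bigr).$$
By Lemma \ref{model} $(ii)$ and $(iii)$, the metric $G=G_{F,V}$ satisfies (\ref{hyp}), and $H=(c-1)F'/F+V'/V\geq\max(1,V'/V)$. By (\ref{warp}) and Lemma \ref{model} $(i)$,
\begin{equation}\label{error}
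\Ric_G\geq-C\,H\,G,
\end{equation}
with $C$ depending only on $(g_Z,u_0)$, and not on the model. Now (\ref{gain}) and (\ref{tau}) give
$$\Ric_{e^{-2\epsilon r^a}G}\geq\Bigl(\frac\epsilon4r^{a-1}-C\Bigr)H\,G>\rho\,G\geq\rho\,e^{-2\epsilon r^a}G.$$

\noindent{\bf Convexity of the boundary:}
\smallskip

We have obtained a pair $(g',u')$ on $U\setminus\{r<r_0\}$ with $\Ric_{\bar g'}>\rho\,\bar g'$. The formula for $g'$ involves only $g$, the coordinates $(z,x)$ and functions of $r$. So $g'$ extends smoothly by reflection. The old boundary is therefore totally geodesic, and it is orthogonal to the new face $\{r=r_0\}$.

Since $F'(r_0)=0$, the new face is totally geodesic for $dr^2+F^2g_{\S^{c-1}}+g_Z$. The factor $e^{-2\epsilon r^a}$ increases in the outward direction $-\partial_r$, so this face is convex for $g'$. Lemma \ref{corner} completes the proof of Proposition \ref{drill}.\qed

\section{Closing the fibres}

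\begin{proposition}\label{close}
Let $(g,u)$ be admissible on $U$, and let $\xi$ be a vector bundle of rank $m+1\geq2$ over $U$. Then $\partial D(\xi)$ carries a metric with $\Ric>\rho$. If $\xi$ is trivial of rank $2$, this metric can be taken equal to $g+t^2u^2d\theta^2$, for some constant $t>0$, over any given compact subset of the interior of $U$.
\end{proposition}

\begin{proof}
Fix a metric and a metric connection on $\xi$, and put $w=u^{1/m}$. Given an associated bundle with fibre metric $h$, let $G_t=g+t^2w^2h$ be the metric defined by the connection. Its O'Neill tensor $A$ and the horizontal divergence of $A$ are $O(t)$ in the norm of $G_t$. By \cite[9.36]{Be}, $\Ric_{G_t}$ is thus given by the formulas for a warped product, up to $O(t)$. We apply this to the two pieces of
$$\partial D(\xi)=S(\xi)\cup D(\xi)|_{\partial U}.$$

$\bullet$ On $S(\xi)$, take for $h$ the unit round metric. As $t\to0$, the horizontal Ricci tensor tends to
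$$\Ric_g-m\frac{\nabla^2w}w=\Ric_g-\frac{\nabla^2u}u+\Bigl(1-\frac1m\Bigr)(d\log u)^2>\rho\,g,$$
and the mixed part tends to $0$. The vertical part tends to $+\infty$ if $m\geq2$, and to $-(\tr\nabla^2u)/u>\rho$ if $m=1$. So $\Ric>\rho$ for small $t$. The second fundamental form of the boundary is that of $\partial U$ on horizontal vectors. It is $O(1)$ on vertical vectors, and its mixed part is $O(t)$.

$\bullet$ On $D(\xi)|_{\partial U}$, take for $h$ a round cap smaller than a hemisphere, whose boundary is the unit sphere. Then $\Ric_{G_t}\geq-C\,G_t$, with $C$ independent of small $t$. Let $\varphi$ be a rotation invariant function on the cap which vanishes on its boundary and has positive definite Hessian. Put $\psi=\Lambda t^2\varphi$.

For $G_t$ we have $|d\psi|=O(\Lambda t)$. The Hessian of $\psi$ is at least $c_0\Lambda$ on vertical vectors, for some fixed $c_0>0$. It vanishes on horizontal vectors, and its mixed part is $O(\Lambda t)$. By (\ref{conf}),
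$$\Ric_{e^{-2\psi}G_t}\geq\bigl(c_0\Lambda-C-O(\Lambda t+\Lambda^2t^2)\bigr)G_t.$$
Fix $\Lambda$ large. For small $t$, the metric $e^{-2\psi}G_t$ has $\Ric>\rho$, and it induces the same boundary metric as the first piece. Its second fundamental form is at least $c_1/t$ on vertical vectors, for some fixed $c_1>0$, and its other components are $O(t)$.

Since $\partial U$ is strictly convex, the sum of the two second fundamental forms is positive definite for small $t$. Lemma \ref{glue} gives the required metric. For the last assertion, use the trivial connection.
\end{proof}

\section{Proof of Theorems A and C}

\noindent{\bf Proof of Theorem \ref{C}:}
\smallskip

Take $\rho=0$. In case $(i)$, choose a function $w$ on $B$ with $\tr\nabla^2w=-1$. For small $s>0$, the pair $(g,1+sw)$ has $\Ric_{\bar g}>0$ by (\ref{warp}). Lemma \ref{corner} makes it admissible.

Write $U=U_0\subset U_1\subset\ldots\subset U_l=B$, with one handle added at each step. The cocore of the $i$-th handle is a neat disc in $U_i$. Its codimension is the index of the handle, and its exterior is diffeomorphic to $U_{i-1}$. By Proposition \ref{drill} and descending induction, $U$ carries an admissible pair. Proposition \ref{close} concludes.

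In case $(ii)$, start from $B\times[-1,1]$ with the pair $(g+dt^2,\cos t)$, and apply Lemma \ref{corner}. This manifold is obtained from $U\times[-1,1]$ by attaching handles of the same indices. The disc bundle of $\xi$ over $U\times[-1,1]$ is $D(\xi\oplus\R)$, so the same argument applies.\qed

\medskip
\noindent{\bf Domains of Euclidean space:}

\begin{lemma}\label{handles}
Let $d\geq6$, and let $U\subset\R^d$ be a compact simply connected smooth domain with simply connected boundary components. Then the ball $D^d$ is obtained from $U$ by attaching handles of index at least $3$.
\end{lemma}

\begin{proof}
Place $U$ in the interior of $D^d$, and let $E$ be a component of the closure of $D^d\setminus U$. It meets $U$ along one component $\Sigma$ of $\partial U$, and it is simply connected by van Kampen's theorem. By excision, $H_j(E,\Sigma)$ is a summand of $H_j(D^d,U)$, which vanishes for $j\leq2$. So $(E,\Sigma)$ is $2$-connected.

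A $d$-dimensional cobordism which is $r$-connected relative to its lower end, with $r\leq d-4$, has a handle decomposition without handles of index at most $r$ \cite[Theorem 3]{Wa2}. We apply this with $r=2$. If $\partial E=\Sigma$, we first remove a ball from $E$ and then put it back as a $d$-handle.
\end{proof}

\noindent{\bf Proof of Theorem \ref{A}:}
\smallskip

Fix $0<\rho<n-1$ and $\lambda>n$. By a {\sl test space} for a pair $(g,u)$ we mean an $n$-dimensional space of smooth functions, compactly supported in the interior, whose non-zero elements satisfy
$$\int|d\varphi|^2u\,dv_g<\lambda\int\varphi^2u\,dv_g.$$

Start with the round hemisphere $\{x_n>0\}\subset\S^{n-1}$ and $u=x_n$. Then $\bar g$ is the round metric of $\S^n\setminus\S^{n-2}$, and $1,x_1,\ldots,x_{n-1}$ are eigenfunctions of $\S^n$ with eigenvalues $0,n,\ldots,n$. Since $\S^{n-2}$ has codimension two, a logarithmic cutoff in $x_n$ changes these functions arbitrarily little in $H^1(\S^n)$. So for small $\eta>0$, the ball $\{x_n\geq\eta\}$ carries an admissible pair with a test space.

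A test space can be kept through each drilling. Indeed, if $Z$ has codimension $c\geq3$, multiplication by $\chi(d(\cdot,Z)/s)$ changes a test function by $O(s^{(c-2)/2})$ in $H^1$. For small $s$ we get a test space which vanishes on a neighbourhood $O$ of $Z$ and of the boundary. We then apply Proposition \ref{drill} with this $O$.

By Lemma \ref{handles} and the induction above, $U$ carries an admissible pair with a test space. Proposition \ref{close} gives a metric on $M=\partial(U\times D^2)$ with $\Ric>\rho$, equal to $g+t^2u^2d\theta^2$ over the supports of the test functions. These functions lift to $M$ with the same Rayleigh quotients, so $\lambda_{n-1}<\lambda$ by the min-max principle. After multiplying the metric by $\rho/(n-1)$, we have
$$\Ric\geq n-1\qquad\mbox{and}\qquad\lambda_{n-1}<\frac{n-1}\rho\,\lambda.$$
Letting $\rho\to n-1$ and $\lambda\to n$ proves property $(P)$.\qed

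\begin{remark}
The assumption $n\geq7$ was used only in Lemma \ref{handles}. The ball $D^{n-1}$ is obtained from $\S^{n-2}\times[0,1]$ by attaching one handle of index $n-1$. So $\S^{n-2}\times\S^2$ has property $(P)$ as soon as $n\geq4$.
\end{remark}

\noindent{\bf Proof of Corollaries \ref{half} and \ref{product}:}
\smallskip

We use Wall's embedding theorem \cite{Wa1}. Let $K$ be a finite complex of dimension at most $k\leq d-3$. Then a $(2k-d+1)$-connected map from $K$ to a $d$-manifold is homotopic to a homotopy equivalence onto a compact smooth domain $U$, with $\partial U$ connected and $\pi_1(\partial U)\cong\pi_1(U)$.

Take $k=\lfloor n/2\rfloor$ and $d=n-1$, and let $K$ be the $k$-skeleton of $Y$. Then $k\leq d-3$ and $2k-d+1\leq2$, and any map $K\to\R^d$ is $2$-connected. So Theorem \ref{A} applies to a domain $U\simeq K$. Put $W=U\times D^2$ and $M=\partial W$. Both are simply connected, and $H_j(W,M)\cong H^{n+1-j}(K)=0$ for $j\leq n-k$. As $n-k\geq k$, the composite $M\to W\simeq K\to Y$ is $k$-connected. This is Corollary \ref{half}.

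For Corollary \ref{product}, embed $X$ in $\R^{2m}$ and let $U$ be a tubular neighbourhood. Let $\xi$ be the pull-back to $U$ of $TX\oplus\R^{q+1-2m}$. Then $D(\xi)\cong X\times D^{q+1}$. Lemma \ref{handles} and Theorem \ref{C} $(i)$, with $B$ a round hemisphere, conclude.\qed

\section{Proof of Theorem B}

The geometric part of Theorem \ref{B} is Theorem \ref{A}. What remains is a topological statement:

\begin{proposition}\label{rational}
Let $d\geq6$, and let $K$ be a finite simply connected CW complex of dimension $k\leq d-3$. Then some compact simply connected smooth domain $U\subset\R^d$, with simply connected boundary, has the rational homotopy type of $K$.
\end{proposition}

We first split a rational sphere into two pieces, one of which is $K$, using an algebraic model of the kind studied in \cite{LS}. We then realize this splitting by exchanging handles, as in W.~Browder's splitting theorem \cite{Br}, but with rational coefficients, as in \cite{Su}. Homology is rational unless otherwise stated. We refer to \cite{FHT} for rational homotopy theory.

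\medskip
\noindent{\bf A decomposition of the rational sphere:}
\smallskip

Truncating the minimal model of $K$ gives a finite-dimensional commutative cochain algebra $A_1$ which models $K$, with $A_1^0=\Q$, $A_1^1=0$ and $A_1^j=0$ for $j>k$. Let $A'$ be the dual differential $A_1$-module, graded by $A'^j={\rm Hom}(A_1^{d-1-j},\Q)$. It lies in degrees $2$ to $d-1$, with $A'^{d-2}=0$ and $A'^{d-1}=\Q$. Put
$$A_0=A_1\oplus A'\quad\mbox{with }A'\cdot A'=0,\qquad A_2=\Q\oplus\bigoplus_{j<d-1}A'^j.$$
Then $A_1$ and $A_2$ are cochain subalgebras of $A_0$, and they have the following properties:

$\bullet$ $H^*(A_0)$ satisfies Poincar\'e duality in dimension $d-1$.

$\bullet$ $H^j(A_1)\oplus H^j(A_2)\to H^j(A_0)$ is bijective for $0<j<d-1$, and the left side vanishes for $j\geq d-1$.

Realize the two inclusions by maps $Y_0\to Y_1$ and $Y_0\to Y_2$ of simply connected rational CW complexes. Using mapping cylinders, we assume that these maps are inclusions. Then $Y_1$ is the rationalization of $K$, and the pairs $(Y_1,Y_0)$ and $(Y_2,Y_0)$ are $2$-connected. The space $Y=Y_1\cup_{Y_0}Y_2$ is simply connected and has the rational homology of $\S^d$. So there is a rational equivalence $f:\S^d\to Y$.

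\medskip
\noindent{\bf Splittings of $\S^d$:}
\smallskip

By a {\sl splitting} we mean a decomposition $\S^d=U_1\cup U_2$ into compact PL $d$-manifolds which meet exactly along their common boundary $U_0$, together with a rational equivalence $f:\S^d\to Y$ such that $f(U_i)\subset Y_i$ for $i=0,1,2$. Since $Y_0$ is bicollared in $Y$, splittings exist by transversality.

They can be changed by the following {\sl transfer}. Let $T\subset U_2$ be a collar of $U_0$ with some handles attached. Suppose that $f|_T$ can be deformed into $Y_0$, within $Y_2$ and relative to $U_0$. Extending this homotopy over $U_2$, we get a new splitting with $U_1$ replaced by $U_1\cup T$. The same holds with the indices $1$ and $2$ exchanged.

We first make $U_0$, $U_1$ and $U_2$ simply connected. Since $(Y_2,Y_0)$ is $2$-connected, we can transfer all handles of index at most $2$ in a decomposition of $(U_2,U_0)$. The sphere is then obtained from $U_1$ by attaching handles of index at least $3$, so $U_1$ is simply connected. Next transfer all handles of index at most $2$ of $(U_1,U_0)$. This makes $U_2$ simply connected. It keeps $U_1$ simply connected, because the dual handles have index at least $d-2\geq3$. Now $U_1$ is built on $U_0$ with handles of index at least $3$, so $U_0$ is simply connected too.

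Among the splittings with $U_0$, $U_1$ and $U_2$ simply connected, choose one which minimizes $\dim H_*(U_1)$. By Alexander duality this number equals $\dim H_*(U_2)$.

\medskip
\noindent{\bf A minimal splitting has the right homology:}
\smallskip

Write $f_i:U_i\to Y_i$ for the restrictions of $f$, and $N_j(U_i)$ for the kernel of $f_{i*}$ in degree $j$. By naturality of the Mayer--Vietoris sequence, $f_{0*}[U_0]\neq0$. Poincar\'e duality in $Y_0$ then shows that $f_0^*$ is injective. Since $H^*(Y_i)\to H^*(Y_0)$ is injective, every $f_i^*$ is injective, and so every $f_{i*}$ is surjective. By Mayer--Vietoris and Poincar\'e duality, for $0<j<d-1$,
$$N_j(U_0)\cong N_j(U_1)\oplus N_j(U_2),\qquad\dim N_j(U_0)=\dim N_{d-1-j}(U_0).$$

Suppose that some $N_j(U_0)$ is non-zero, and take $j$ minimal. Then $2\leq j\leq(d-1)/2$. The rest of the argument is symmetric in $1$ and $2$, so we may choose $x\in N_j(U_0)$ with non-zero image in $H_j(U_1)$ and zero image in $H_j(U_2)$. The rational Hurewicz theorem gives
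$$\pi_{j+1}(f_i)\otimes\Q\cong H_{j+1}(f_i)\cong N_j(U_i).$$
So a non-zero multiple of $x$ comes from an element of $\pi_{j+1}(f_0)$ which maps to zero in $\pi_{j+1}(f_2)$. This element lifts to $\pi_{j+2}$ of the map of pairs $(U_2,U_0)\to(Y_2,Y_0)$. The lift gives a class $\alpha\in\pi_{j+1}(U_2,U_0)$ which maps to zero in $\pi_{j+1}(Y_2,Y_0)$, and whose boundary represents a non-zero multiple of $x$.

We now use Hudson's embedding theorem \cite[Chapter VIII]{Hu}. If $m\leq d-3$ and $Q$ is a PL $d$-manifold with $(Q,\partial Q)$ $(2m-d+1)$-connected, then every element of $\pi_m(Q,\partial Q)$ is represented by a properly embedded PL disc. Here $m=j+1\leq d-3$ and $2m-d+1\leq2$. The pair $(U_2,U_0)$ is $2$-connected, since both spaces are simply connected and $H_2(U_2,U_0;\Z)\cong H_1(U_1;\Z)=0$. So $\alpha$ is represented by an embedded disc.

As $f_*\alpha=0$, we can transfer the handle formed by a regular neighbourhood of this disc. The handle has index $j+1\geq3$ and its dual has index $d-j-1\geq3$, so all three pieces remain simply connected. Its attaching sphere is non-zero in $H_j(U_1)$, so $\dim H_*(U_1)$ drops by one. This contradicts minimality.

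Hence $N_j(U_1)=0$ for $j<d-1$. Also $H_j(U_1)=0$ for $j\geq d-1$, because $U_2$ is non-empty and connected. Thus $f_1$ is a rational equivalence. Finally, replace $U_1$ by a smooth regular neighbourhood \cite{Hi}, which is PL homeomorphic to it. This neighbourhood misses a point of $\S^d$, so it lies in $\R^d$. Proposition \ref{rational} is proved.\qed

\medskip
\noindent{\bf End of the proof of Theorem \ref{B}:}
\smallskip

Apply Proposition \ref{rational} with $d=n-1$. The manifold
$$M=\partial(U\times D^2)=(U\times\S^1)\cup(\partial U\times D^2)$$
is simply connected and retracts onto $U\times\{1\}$. It has property $(P)$ by Theorem \ref{A}.

The subspace $R=(U\times\{1\})\cup(\partial U\times D^2)$ deformation retracts onto $U\times\{1\}$, and $M/R$ is the suspension of $U/\partial U$. Hence $H^*(M)=H^*(U)\oplus I$, where $I=H^*(M,R)$ satisfies $I^2=0$. Moreover
$$I^j\cong H^{j-1}(U,\partial U)\cong H_{n-j}(U),$$
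compatibly with the action of $H^*(U)$.

If $K$ is a closed manifold of dimension $n-q$, it follows that $I$ is a free $H^*(U)$-module on one class $w$ of degree $q$. Since $w^2=0$, this class is induced by a map from $M$ to the rational sphere $\S^q_\Q$. The resulting map $M\to U\times\S^q_\Q$ is an isomorphism in rational cohomology, hence a rational equivalence.\qed

\section{Optimality of Theorem A}

By Theorem \ref{Aubry}, one cannot replace $\lambda_{n-1}$ by $\lambda_n$ in Theorem \ref{A}. The range $k=\lfloor n/2\rfloor$ in Corollary \ref{half} is also optimal. Indeed, a $(k+1)$-connected map $M\to\S^{k+1}$ would make $M$ $k$-connected with $H_{k+1}(M)\neq0$, which contradicts Poincar\'e duality. It remains to show that simple connectivity is necessary, which is Theorem \ref{D}.

Let $M_i$ be a sequence with $\Ric\geq n-1$ and $\lambda_{n-1}\to n$. It suffices to show that $M_i$ is simply connected along a subsequence. Let $\widetilde M_i$ be the universal cover, which is compact. Let
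$$\Phi_i=(f_1,\ldots,f_{n-1}):\widetilde M_i\to\R^{n-1}$$
consist of the lifts of orthogonal eigenfunctions for $\lambda_1,\ldots,\lambda_{n-1}$, each of mean square $\frac1{n+1}$.

\begin{lemma}\label{fibre}
Along a subsequence, $\Phi_i$ has a regular value whose preimage is a single circle.
\end{lemma}

Admit this for a moment. The circle is invariant under the deck group, so its image $\gamma\subset M_i$ generates $\pi_1(M_i)$. Thus $\pi_1(M_i)=H_1(M_i;\Z)$ is cyclic, generated by $[\gamma]$. Now $\gamma$ is a regular fibre of a map $M_i\to\R^{n-1}$. So it bounds the preimage of a generic half-line, which is a compact surface with trivial normal bundle. Therefore $H_1(M_i;\Z/2)=0$ and $M_i$ is orientable. The surface is then orientable as well, so $[\gamma]=0$ over $\Z$. This proves Theorem \ref{D}.

To prove Lemma \ref{fibre} we rescale at a point chosen by a maximal function, as in \cite{KW}.

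\medskip
\noindent{\bf Choice of the fibre:}
\smallskip

Let $\Gamma=(\langle\nabla f_a,\nabla f_b\rangle)_{a,b}$. By \cite[Lemme 11]{Au}, the $f_a$ and their gradients are uniformly bounded. By the same lemma, $\Gamma_{ab}+f_af_b=\delta_{ab}+o(1)$ outside a set of relative volume $o(1)$. By Bochner's formula, the mean of $|\nabla^2\Phi_i|^2$ is bounded. The mean of $|\Phi_i|^2$ is $\frac{n-1}{n+1}$, so the set $\{|\Phi_i|^2\leq\frac n{n+1}\}$ has relative volume at least $\frac1n$.

By the weak maximal inequality, there is thus a set of positive measure of points $p$ at which
$$|\Phi_i(p)|^2\leq\frac n{n+1},\qquad\Gamma(p)\geq\frac{\rm Id}{2(n+1)},\qquad\sup_{r>0}\frac1{{\rm Vol}\,B(p,r)}\int_{B(p,r)}|\nabla^2\Phi_i|^2\leq C(n).$$
As $\Phi_i$ is a submersion at these points, Sard's theorem lets us choose one of them, $p_i$, such that $y_i=\Phi_i(p_i)$ is a regular value. Summing the Poincar\'e inequality over dyadic balls shows that the mean of $|\Gamma-\Gamma(p_i)|$ on $B(p_i,r)$ is at most $C(n)r$.

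Let $\gamma_i=\Phi_i^{-1}(y_i)$, and let $r_i\in(0,\pi]$ be its diameter in $\widetilde M_i$. From now on we divide distances by $r_i$ and put $\Psi_i=(\Phi_i-y_i)/r_i$. Along a subsequence, $r_i$ converges and $(\widetilde M_i,p_i,\Psi_i)$ converges to a limit $(X,p,\Psi)$. The set $L=\Psi^{-1}(0)$ contains two points at distance $1$.

\medskip
\noindent{\bf The limit fibre:}
\smallskip

If $r_i\to0$, the Laplacians of the $\Psi_i$ tend to $0$ uniformly. On every ball, their Hessians tend to $0$ and $\Gamma$ tends to a constant positive definite matrix, both in the mean. By the almost splitting theory of \cite{CC0}, $X=\R^{n-1}\times Y$ and $\Psi$ is the projection followed by a linear isomorphism. By \cite{Gi}, $Y$ is a point or an ${\rm RCD}(0,1)$ space.

If $\lim r_i>0$, then up to scale $X$ is an ${\rm RCD}(n-1,n)$ space, and the $f_a$ converge to orthogonal eigenfunctions with eigenvalue $n$ \cite{CC1}. By Ketterer's form of the Obata theorem \cite{Ke}, $X$ is a warped product $\S^{n-1}_+\times_{x_n}Y$, with $Y$ as above, and the limit functions are $x_1,\ldots,x_{n-1}$. Since $|y_i|^2\leq\frac n{n+1}$, the set $L$ is the fibre over an interior point of the hemisphere.

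In both cases $L$ is a copy of $Y$ and is not a point. So $Y$ is a connected $1$-manifold, possibly with boundary \cite{KL}, and $X$ has dimension $n$. By \cite{CC1} the sequence is then non-collapsed, and the singular set of $X$ has codimension at least two. Hence $Y$ has no boundary. In conclusion, {\sl $L$ is connected, and near $L$ the space $X$ is a smooth Riemannian $n$-manifold on which $\Psi$ is a smooth submersion.}

\medskip
\noindent{\bf Connectedness of $\gamma_i$:}
\smallskip

We use the canonical Reifenberg theorem \cite[Theorem 7.10]{CJN} in the following form. There is $\delta(m)>0$ such that, on an $m$-manifold with $\Ric\geq0$, a harmonic $\delta$-Gromov--Hausdorff approximation from $B(x,1/\delta)$ to the corresponding ball of $\R^m$ is injective on $B(x,1)$.

Let $q\in L$ and $q_i\to q$. On $\widetilde M_i\times\R$ the functions
$$h_a(x,t)=r_i^{-1}\bigl(f_a(x)\cosh(r_i\sqrt{\lambda_a}\,t)-y_{i,a}\bigr)=\Psi_{i,a}(x)+O(t^2)$$
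are harmonic. Take $s>0$ small and then $i$ large. At scale $s$ around $(q_i,0)$, the manifold is as close to $\R^{n+1}$ as we wish. After a fixed linear change, $h_1,\ldots,h_{n-1}$ are close to $n-1$ of the Euclidean coordinates. Complete them by the function $t$ and by a harmonic approximation $h_n$ of the remaining coordinate \cite{CC0}. The resulting map is injective on the ball of radius $s$.

Restricting to $t=0$, we get a continuous injection $B(q_i,s)\to\R^n$. We may assume that it distorts distances by at most $s/100$ and sends $q_i$ within $s/100$ of the origin. By invariance of domain it is a chart, and its image contains $B(0,3s/4)$. In this chart $\gamma_i$ is the last coordinate axis. So $\gamma_i\cap B(q_i,s/2)$ is non-empty and lies in a single component of $\gamma_i$.

Since $\gamma_i$ has diameter $1$, it follows that $L$ is compact and is the Hausdorff limit of $\gamma_i$. Suppose that, along a subsequence, $\gamma_i$ were the disjoint union of two non-empty closed sets. Their limits would cover the connected set $L$, and so would share a point $q$. This contradicts the previous paragraph. Hence $\gamma_i$ is connected for large $i$, and Lemma \ref{fibre} is proved.\qed

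\begin{thebibliography}{HNW}
\small

\bibitem[An1]{An1} {\sc M.~Anderson}, {\em Metrics of positive Ricci curvature with large diameter}, Manuscripta Math. {\bf 68} (1990), 405--415.

\bibitem[An2]{An2} {\sc M.~Anderson}, {\em Short geodesics and gravitational instantons}, J. Differential Geom. {\bf 31} (1990), 265--275.

\bibitem[An3]{An3} {\sc M.~Anderson}, {\em Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. {\bf 68} (1992), 67--82.

\bibitem[Au]{Au} {\sc E.~Aubry}, {\em Pincement sur le spectre et le volume en courbure de Ricci positive}, Ann. Sci. \'Ecole Norm. Sup. {\bf 38} (2005), 387--405; numbering as in arXiv:math/0505408.

\bibitem[Be]{Be} {\sc A.~Besse}, {\em Einstein manifolds}, Springer (1987).

\bibitem[Br]{Br} {\sc W.~Browder}, {\em Embedding 1-connected manifolds}, Bull. Amer. Math. Soc. {\bf 72} (1966), 225--231.

\bibitem[Bu]{Bu} {\sc B.~Burdick}, {\em Ricci-positive metrics on connected sums of projective spaces}, Differential Geom. Appl. {\bf 62} (2019), 212--233.

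\bibitem[CC1]{CC0} {\sc J.~Cheeger, T.~Colding}, {\em Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. {\bf 144} (1996), 189--237.

\bibitem[CC2]{CC1} {\sc J.~Cheeger, T.~Colding}, {\em On the structure of spaces with Ricci curvature bounded below, I and III}, J. Differential Geom. {\bf 46} (1997), 406--480, and {\bf 54} (2000), 37--74.

\bibitem[CJN]{CJN} {\sc J.~Cheeger, W.~Jiang, A.~Naber}, {\em Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. {\bf 193} (2021), 407--538.

\bibitem[Co]{Co} {\sc T.~Colding}, {\em Shape of manifolds with positive Ricci curvature}, and {\em Large manifolds with positive Ricci curvature}, Invent. Math. {\bf 124} (1996), 175--191 and 193--214.

\bibitem[CW]{CW} {\sc D.~Crowley, D.~Wraith}, {\em Positive Ricci curvature on highly connected manifolds}, J. Differential Geom. {\bf 106} (2017), 187--243.

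\bibitem[FHT]{FHT} {\sc Y.~F\'elix, S.~Halperin, J.-C.~Thomas}, {\em Rational homotopy theory}, Springer (2001).

\bibitem[Gi]{Gi} {\sc N.~Gigli}, {\em The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[GL]{GL} {\sc M.~Gromov, H.~B.~Lawson}, {\em The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. {\bf 111} (1980), 423--434.

\bibitem[Hi]{Hi} {\sc M.~Hirsch}, {\em Smooth regular neighborhoods}, Ann. of Math. {\bf 76} (1962), 524--530.

\bibitem[Hu]{Hu} {\sc J.~Hudson}, {\em Piecewise linear topology}, Benjamin (1969).

\bibitem[HNW]{HNW} {\sc E.~Hupp, A.~Naber, K.-H.~Wang}, {\em Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. {\bf 29} (2025), 443--477.

\bibitem[KW]{KW} {\sc V.~Kapovitch, B.~Wilking}, {\em Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

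\bibitem[Ke]{Ke} {\sc C.~Ketterer}, {\em Obata's rigidity theorem for metric measure spaces}, Anal. Geom. Metr. Spaces {\bf 3} (2015), 278--295.

\bibitem[KL]{KL} {\sc Y.~Kitabeppu, S.~Lakzian}, {\em Characterization of low dimensional $RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces {\bf 4} (2016), 187--215.

\bibitem[LS]{LS} {\sc P.~Lambrechts, D.~Stanley}, {\em Algebraic models of Poincar\'e embeddings}, Algebr. Geom. Topol. {\bf 5} (2005), 135--182.

\bibitem[Li]{Li} {\sc W.-Q.~Li}, {\em Positive Bakry--\'Emery Ricci curvature on homotopy spheres}, arXiv:2608.24394.

\bibitem[Lo]{Lo} {\sc J.~Lott}, {\em Some geometric properties of the Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. {\bf 78} (2003), 865--883.

\bibitem[Ot]{Ot} {\sc Y.~Otsu}, {\em On manifolds of positive Ricci curvature with large diameter}, Math. Z. {\bf 206} (1991).

\bibitem[Per]{Per} {\sc G.~Perelman}, {\em Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison geometry, MSRI Publ. {\bf 30} (1997), 157--163.

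\bibitem[Pet]{Pe} {\sc P.~Petersen}, {\em On eigenvalue pinching in positive Ricci curvature}, Invent. Math. {\bf 138} (1999), 1--21; erratum, {\bf 155} (2004), 223.

\bibitem[Re]{Re} {\sc P.~Reiser}, {\em Generalized surgery on Riemannian manifolds of positive Ricci curvature}, Trans. Amer. Math. Soc. {\bf 376} (2023), 3397--3418.

\bibitem[RT]{RT} {\sc P.~Reiser, F.~Tripaldi}, {\em Surgery and positive Bakry--\'Emery Ricci curvature}, preprint (2024).

\bibitem[ScY]{ScY} {\sc R.~Schoen, S.-T.~Yau}, {\em On the structure of manifolds with positive scalar curvature}, Manuscripta Math. {\bf 28} (1979), 159--183.

\bibitem[ShY]{SY} {\sc J.-P.~Sha, D.~Yang}, {\em Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. {\bf 33} (1991), 127--137.

\bibitem[Su]{Su} {\sc D.~Sullivan}, {\em Infinitesimal computations in topology}, Publ. Math. IH\'ES {\bf 47} (1977), 269--331.

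\bibitem[Wa1]{Wa1} {\sc C.~T.~C.~Wall}, {\em Classification problems in differential topology IV. Thickenings}, Topology {\bf 5} (1966), 73--94.

\bibitem[Wa2]{Wa2} {\sc C.~T.~C.~Wall}, {\em Geometrical connectivity I}, J. London Math. Soc. (2) {\bf 3} (1971), 597--604.

\bibitem[Wr]{Wr} {\sc D.~Wraith}, {\em Surgery on Ricci positive manifolds}, J. Reine Angew. Math. {\bf 501} (1998), 99--113.

\bibitem[Zh]{Zh} {\sc S.~Zhou}, {\em Examples of Ricci limit spaces with infinite bubbles}, arXiv:2611.33884.

\end{thebibliography}
\end{document}
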